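\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spn}{span}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bk}{\mathbf k}
\newcommand{\lr}[1]{\langle #1\rangle}

\title{Plabic tangles and the boundaries of the amplituhedron}
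\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arkani-Hamed, Bai and Lam conjectured that tree amplituhedra are positive geometries. We decide this conjecture in the physical case $m=4$, by describing all iterated boundaries of $\A_{n,k,4}(Z)$ with an algebraic form of plabic tangles. For all $n$, $k$ and $Z$, every iterated boundary is a coherently oriented region in a rational variety and carries a nonzero form. These forms satisfy the full residue recursion, with maximal residues $\pm1$. The remaining axiom, uniqueness of the forms, is false. For generic $Z$, a promoted $4$-mass box gives an iterated boundary of $\A_{32,16,4}(Z)$ whose canonical sheaf is trivial. Thus the conjecture fails as stated, and it holds once uniqueness is replaced by the vanishing of the geometric genus of smooth models.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
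\tableofcontents

\section{Introduction}

The \emph{positive Grassmannian} $\Gr^{\ge0}_{k,n}$ parametrizes the $k$-planes in $\R^n$ with nonnegative Pl\"ucker coordinates \cite{Pos}. An $n\times(k+m)$ matrix $Z$ with positive maximal minors sends such a plane $C$ to a point $CZ\in\Gr_{k,k+m}$, and these points form the \emph{tree amplituhedron} $\A_{n,k,m}(Z)$. Arkani-Hamed and Trnka \cite{AT} proposed that for $m=4$ a differential form with logarithmic poles on the boundary of this set encodes the tree amplitudes of $\mathcal N=4$ super Yang--Mills theory. To make the proposal precise, Arkani-Hamed, Bai and Lam defined \emph{positive geometries}, and conjectured that amplituhedra are examples \cite[Conjecture 6.3]{ABL}.

The conjecture holds for $k=1$ and for $n=k+m$ \cite{ABL}. Ranestad, Sinn and Telen treated $k=m=2$ \cite{RST}, and Koefler, Pavlov and Sinn recently proved it for $m=2$ and all $k$ \cite{KPS}. For $m=4$, the BCFW tilings \cite{ELT,ELPSTW,Gal} provide a candidate for the top form. The definition asks for much more, because it is recursive. Every iterated boundary must be coherently oriented, it must carry a nonzero form whose residues are the forms of its own boundaries, and this form must be unique. Dian, Heslop and Stewart \cite{DHS} found that the loop amplituhedron already violates the first requirement. It has \emph{internal boundaries}, where two oppositely oriented regions meet.

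In this paper we determine which of the three requirements hold for $m=4$. Boundary components are always normalized; see Definition~\ref{def:posgeom}.

\begin{theorem*}[Theorem~\ref{thm:main}]
For all $n\ge k+4$ and all positive $Z$, every iterated boundary of $\A_{n,k,4}(Z)$ is a coherently oriented region in a rational variety. The iterated boundaries carry nonzero rational top forms which satisfy the residue recursion and have no other poles. In particular there are no internal boundaries, and all maximal residues are $\pm1$.
\end{theorem*}

\begin{theorem*}[Theorem~\ref{thm:counter}]
For generic positive $Z$, some iterated boundary of $\A_{32,16,4}(Z)$ is a normal variety of dimension $32$ with a nonzero top form that has no poles. Hence $\A_{32,16,4}(Z)$ is not a positive geometry.
\end{theorem*}

The two theorems are compatible because the variety in the second one is singular, and its extra form acquires poles on every resolution. On a smooth variety, the uniqueness axiom says exactly that the geometric genus is zero. If one adopts that birational condition as the axiom, then the first theorem proves the conjecture for $m=4$. With the axiom as originally stated, the second theorem disproves it. We do not claim that $(32,16)$ is the smallest counterexample.

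Our method comes from the \emph{plabic tangles} of Even-Zohar, Parisi, Sherman-Bennett, Tessler and Williams \cite{EPSTW}, which were introduced to study cluster structures. There, a plabic \emph{core} imposes linear relations on a configuration of vectors and passes new vectors to inner disks called \emph{blobs}. These vector-relation configurations, adapted from \cite{AGPR}, solve the equation $C\cdot z=0$ and so compute the fibers of the amplituhedron map. We use tangles to describe boundaries. The core records the relations forced on a boundary, and each blob holds a smaller amplituhedron. Section~\ref{sec:tangles} isolates the two properties of tangles that we need. We then show that taking a boundary either cuts a blob along a chord (Section~\ref{sec:chord}) or degenerates the core along a toric divisor (Section~\ref{sec:core}), and that both operations preserve these properties.

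The first operation extends the factorization of facets observed in \cite{AT}. We rely on the theorem of Even-Zohar, Lakrec and Tessler \cite{ELT} that locates the topological boundary of the amplituhedron. The forms are constructed by mixed Hodge theory, following Brown and Dupont \cite{BD}.

Finally, in Section~\ref{sec:box} we reach a boundary whose core has intersection number two. It is the $4$-mass box of \cite[Section 10]{EPSTW}, applied to four lines of which two are built from a common, repeatedly promoted line. Using that line twice raises the degree of the discriminant until the associated double cover has trivial canonical sheaf.

\section{Background}

\subsection{Total positivity}
We write $\Delta_J(C)$ for the Pl\"ucker coordinates of a subspace $C\subset\R^n$. It is \emph{totally nonnegative} (TNN) or \emph{totally positive} (TP) if they can be scaled to be all nonnegative or all positive. An $n\times r$ matrix is \emph{positive} if its $r\times r$ minors are positive. We use the following standard facts \cite{Pos,Kar}.

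\begin{enumerate}[label=(T\arabic*)]
\item The TNN subspaces are the limits of TP subspaces. A matrix with nonnegative minors takes a TNN subspace on which it is injective to a TNN subspace. If $g_\varepsilon$ is the exponential of $\varepsilon>0$ times the adjacency matrix of the path $1,\dots,n$, then $g_\varepsilon$ is symmetric and takes TNN subspaces to TP subspaces.
\item A vector in a TNN subspace of dimension $s$ changes sign at most $s-1$ times. A positive $n\times r$ matrix is injective on every TNN subspace of dimension at most $r$.
\item If $C$ is TNN and $I$ is an interval, then $C\cap\R^I$ is TNN. So a nonzero TNN subspace contains TNN subspaces of all smaller dimensions, and in particular a nonzero nonnegative vector.
\item The \emph{twisted shift} $(x_1,\dots,x_n)\mapsto(x_2,\dots,x_n,(-1)^{s-1}x_1)$ preserves the TNN subspaces of dimension $s$.
\end{enumerate}

\begin{lemma}\label{lem:phi}
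Let $Z$ be a positive $n\times r$ matrix and $s\le r$. There is a linear form $\varphi_s$ on $\bigwedge^s\R^r$ with $\varphi_s(\xi Z)>0$ for every nonzero $\xi\in\bigwedge^s\R^n$ with nonnegative coordinates.
\end{lemma}

\begin{proof}
Let $W$ be the column span of $Z$. For small $\varepsilon$ the space $Wg_\varepsilon^{-1}$ is TP, so it contains a TNN subspace of dimension $s$. Applying $g_\varepsilon$ gives a TP subspace of $W$. The pairing with its Pl\"ucker vector factors through $Z$.
\end{proof}

\subsection{The amplituhedron}
From now on $m=4$, $k\ge1$, $n\ge k+4$, and $Z$ is a positive $n\times(k+4)$ matrix with column span $W$. For $Y\in\Gr_{k,k+4}$, the rows of $Z$ give vectors $z_1,\dots,z_n$ in the $4$-dimensional space $\R^{k+4}/Y$. Taking the row span of the matrix $z=(z_1\cdots z_n)$ identifies $\Gr_{k,k+4}$ with $\Gr_4(W)$. For a TNN $k$-plane $C$, we have $Y=CZ$ if and only if $C\perp z$.

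\begin{theorem}[{\cite[Section 8]{ELT}}]\label{thm:ELT}
At every point of the topological boundary of $\A_{n,k,4}(Z)$, one of the determinants $\lr{z_i\,z_{i+1}\,z_j\,z_{j+1}}$ vanishes, where $\{i,i+1\}$ and $\{j,j+1\}$ are disjoint pairs of cyclically consecutive indices.
\end{theorem}

\begin{lemma}\label{lem:interior}
If none of these determinants vanishes at $Y\in\A_{n,k,4}(Z)$, then $Y=C'Z$ for some TP $k$-plane $C'$.
\end{lemma}

\begin{proof}
Write $z=C^\perp\cap W$ with $C$ TNN. Choose a compact connected neighborhood $\mathcal N$ of $z$ in $\Gr_4(W)$ on which the determinants do not vanish. For small $\varepsilon$ they do not vanish on $\mathcal Ng_\varepsilon\subset\Gr_4(Wg_\varepsilon)$ either. This set contains the point $C^\perp\cap Wg_\varepsilon$ of the amplituhedron of $Wg_\varepsilon$, so by Theorem~\ref{thm:ELT} it lies in that amplituhedron. Thus $zg_\varepsilon\perp C''$ for some TNN $C''$, and we take $C'=C''g_\varepsilon$.
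\end{proof}

\subsection{Positive geometries}
Let $X$ be a normal irreducible projective variety of dimension $d$, defined over $\R$. A \emph{region} $X_{\ge0}$ is the closure of a nonempty open semialgebraic subset of the smooth real locus, with an orientation on a dense open semialgebraic part. It is \emph{coherent} if the orientation extends to the whole interior of $X_{\ge0}$ in the smooth real locus. Throughout, a \emph{general} point of a variety is one outside a suitable proper subvariety.

A prime divisor of $X$ is a \emph{wall} if it meets the boundary of $X_{\ge0}$ in dimension $d-1$. Near a general such boundary point, $X_{\ge0}$ is a half-space, so Stokes' rule gives an orientation. These points determine a region in the normalization of the wall, called a \emph{boundary component}. The \emph{iterated boundaries} of $(X,X_{\ge0})$ are the pair itself, its boundary components, their boundary components, and so on. Unrolling the recursion in \cite{ABL} gives the following definition.

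\begin{definition}\label{def:posgeom}
The pair $(X,X_{\ge0})$ is a \emph{positive geometry} if the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item Every iterated boundary is coherent.
\item Every iterated boundary carries a nonzero rational top form. On a point the form is $\pm1$, according to the orientation. Otherwise it has a simple pole along each wall, with residue the form of that boundary component, and it is regular along all other prime divisors.
\item In positive dimension each form is determined by its residues. Equivalently, no iterated boundary of positive dimension has a nonzero top form that is regular on its smooth locus.
\end{enumerate}
\end{definition}

\section{Tangles and their regions}\label{sec:tangles}

\subsection{Tangles and positive distributions}
A plabic tangle \cite[Section 4]{EPSTW} with variable edge weights determines a space of linear relations among the boundary vectors, and a sequence of vectors around each blob. We keep only these data, and impose as axioms the two consequences of planarity that we need.

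\begin{definition}\label{def:tangle}
Let $T$ be a split real torus and $\F=\R(T)$. A \emph{tangle} over $T$ consists of a nonzero decomposable $c\in\bigwedge^{k_0}\F^n$ with $k_0\le k$, and an ordered list of blobs. The span $C_0$ of $c$ is the \emph{core}, and we put $E=\F^n/C_0$. A \emph{blob} $D$ is a sequence $v_1,\dots,v_d\in E$ with $d=|D|\ge5$, indexed cyclically, which satisfies two conditions.
\begin{enumerate}[label=(B\arabic*)]
\item Each \emph{corner} $P_u=\spn(v_{u-1},v_u,v_{u+1})$ has dimension $3$.
\item There are subspaces $P_u\subset U_u\subset E$, called \emph{petals}, such that each standard basis vector $e_i$ lies in some petal, each other blob lies entirely in some petal, and
\[\sum_u(\dim U_u-2)\le\dim E.\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:petal}
Let $D$ be a blob, and let $K_u\subset U_u$ be subspaces with $K_u\cap P_u=0$. Then $v_1,\dots,v_d$ are linearly independent modulo $\sum_uK_u$.
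\end{lemma}

\begin{proof}
Put $L_u=\spn(v_u,v_{u+1})$ and consider the complex
\[0\to\bigoplus_uL_u\to\bigoplus_uU_u\to E\to0,\]
whose first map is $(x_u)\mapsto(x_u-x_{u-1})$. This map is injective because $\bigcap_uL_u=0$ by (B1). The second map is onto by (B2), and the inequality in (B2) then forces exactness.

Suppose $\sum_u(a_uv_u+\kappa_u)=0$ with $\kappa_u\in K_u$. By exactness, $a_uv_u+\kappa_u=x_u-x_{u-1}\in P_u$, so $\kappa_u=0$. Write $x_u=\alpha_uv_u+\beta_uv_{u+1}$. Comparing coefficients in $P_u$ gives $\beta_u=\alpha_{u-1}=0$ for all $u$. Hence all $a_u$ vanish.
\end{proof}

In particular each blob is independent, and we use it as a basis of its span.

An \emph{orthant} is a connected component $O$ of $T(\R)$. Change the signs of the coordinates of $T$ so that they are positive on $O$. An element of $\F$ is \emph{$O$-positive} if it is a ratio of nonzero Laurent polynomials with positive coefficients in these coordinates.

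\begin{definition}\label{def:dist}
A \emph{distribution} is a family $\bk=(k_D)$ of integers with $0\le k_D\le|D|-4$ and $\sum_Dk_D=k-k_0$. A \emph{positive distribution} also includes an orthant $O$ and a sign for $c$ and for each blob vector, subject to the following condition. After inserting the signs, every coordinate of
\[\mu(J)=c\wedge\bigwedge_D\ \bigwedge_{u\in J_D}v_u\]
is zero or $O$-positive, for every family $J=(J_D)$ of subsets $J_D\subset D$ with $|J_D|\equiv k_D\pmod2$.
\end{definition}

When working with one positive distribution, we always insert its signs and set $v_{u+d}=(-1)^{k_D-1}v_u$. The condition then does not depend on where the numbering of a blob starts.

\begin{example}\label{ex:top}
The \emph{trivial tangle} has $T$ a point, $C_0=0$, and the single blob $e_1,\dots,e_n$, with $U_u=P_u$. The distribution $k_D=k$ is positive.
\end{example}

Fix a dense open $T^\circ\subset T$ over which all the data are defined and all ranks are generic. We shrink it when needed. Let $\bk$ be positive and $t\in O\cap T^\circ$, and evaluate the tangle at $t$. A \emph{filling} is a family of subspaces $C_D\subset\spn D\cong\R^d$ of dimensions $k_D$. Let $C\subset\R^n$ be the preimage of $\sum_DC_D$, and let $C^D$ be the preimage of $\sum_{D'\ne D}C_{D'}$. The filling is \emph{direct} if $\dim C=k$. In that case the Pl\"ucker vector of $C$ is
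\begin{equation}\label{eq:filling}
\sum_{|J_D|=k_D}\Big(\prod_D\Delta_{J_D}(C_D)\Big)\mu(J).
\end{equation}
So a direct TNN filling gives a TNN space $C$.

\begin{lemma}\label{lem:generic}
For a general filling, each blob $D$ is independent modulo $C^D$. For every $J\subset D$ with $|J|\le k_D+4$, the space $C_0+\spn(v_u:u\in J)$ lies in a TNN subspace of dimension $k+4$. Hence $Z$ is injective on this space and on any limit of such spaces.
\end{lemma}

\begin{proof}
A general $C_{D'}$ has codimension at least $4$ in $\spn D'$, so it meets every corner of every blob trivially. It lies in one petal of each other blob. Therefore the other blobs satisfy (B1) and (B2) in $E/C_{D'}$. Repeat this for all $D'\ne D$ and apply Lemma~\ref{lem:petal}.

For the second claim, enlarge $J$ to size $k_D+4$ and take a general TP filling. Then $C^D+\spn(v_u:u\in J)$ has dimension $k+4$, and it is TNN by Definition~\ref{def:dist}. The last claim follows from (T2).
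\end{proof}

\subsection{Regions}
Suppose that the tangle has a positive distribution. Put $Y_0=C_0Z$ and $k'=k-k_0$, and let
\[\Y=\{(t,Y)\in T^\circ\times\Gr_{k,k+4}: Y\supset Y_0(t)\}.\]
This is a Grassmann bundle with fiber $\Gr_{k',k'+4}$, so it is smooth and rational. At a real point, $Z$ induces a map $z:E\to Q:=\R^{k+4}/Y$, and we write $z_u=z(v_u)$. The point is \emph{good} if $z$ is injective on all corners. By Lemma~\ref{lem:generic}, the points that are not good have codimension at least $2$.

A \emph{chord} of a blob is a set $S=\{u,u+1,w,w+1\}$ formed by two disjoint edges. If $k'\ge1$, the equation $\lr{z_u\,z_{u+1}\,z_w\,z_{w+1}}=0$ cuts out a Schubert divisor in each fiber, again by Lemma~\ref{lem:generic}. So it defines a reduced irreducible \emph{chord divisor} in $\Y$. If $k'=0$ it has no solutions.

\begin{definition}
For a positive distribution $\bk$, let $R_{\ge0}(\bk)$ be the set of good points $(t,Y)$ with $t\in O$ for which there is a TNN filling contained in $\ker z$. Define $R_{>0}(\bk)$ in the same way with TP fillings.
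\end{definition}

\begin{proposition}\label{prop:region}
Let $\bk$ be a positive distribution.
\begin{enumerate}
\item At a point of $R_{\ge0}(\bk)$, the filling is direct and $Y=CZ$. For each blob $D$, the images of the $v_uZ$ in $\R^{k+4}/C^DZ$ form a positive $d\times(k_D+4)$ matrix $Z_D$.
\item The set $R_{>0}(\bk)$ is open and nonempty. Its closure contains $(t,CZ)$ for every direct TNN filling, and the good points of its closure form $R_{\ge0}(\bk)$.
\item A point of $R_{\ge0}(\bk)$ lies in $R_{>0}(\bk)$ if and only if it lies on no chord divisor.
\item If $\tilde\bk$ is positive and $\tilde k_D\ne k_D$ for some $D$, then $R_{\ge0}(\bk)\cap R_{\ge0}(\tilde\bk)=\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Group the spaces $C_{D'}$, $D'\ne D$, according to the petals of $D$. The sum of each group lies in $\ker z$, so it meets the corresponding corner trivially. By Lemma~\ref{lem:petal}, $D$ is independent modulo $C^D$. This holds for all $D$, so the filling is direct, and $CZ=Y$ by (T2). Each maximal minor of $Z_D$ is the pairing of a nonzero nonnegative element of $\bigwedge^{k+4}\R^n$ with the minors of $Z$, so it is positive. For later use, note that for a chord $S$ and a suitable volume form on $Q$,
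\begin{equation}\label{eq:bracket}
\lr{z_u\,z_{u+1}\,z_w\,z_{w+1}}=\sum_{J\cap S=\emptyset}\Delta_J(C_D)\,\Delta_{J\cup S}(Z_D).
\end{equation}

(2) For a general TP filling, the matrices $Z_D$ are positive by Lemma~\ref{lem:generic}. Then \eqref{eq:bracket} shows that $(t,CZ)$ is good, so it lies in $R_{>0}(\bk)$. Every direct TNN filling is a limit of such fillings. Conversely, a limit of points of $R_{>0}(\bk)$ has a TNN filling in $\ker z$ by compactness. Openness holds because $z$ has rank $4$ on each blob, so its kernel there varies continuously.

(3) One direction follows from \eqref{eq:bracket}. For the other, apply Lemma~\ref{lem:interior} to each $Z_D$ with $k_D\ge1$.

(4) Orient $Y$ by $\varphi_k(Y)>0$. The wedge product of \eqref{eq:filling} with $v_u\wedge v_{u+1}$ is nonzero and nonnegative, so
\[\varphi_{k+2}(Y\wedge v_uZ\wedge v_{u+1}Z)>0.\]
Thus $(t,Y)$ determines the signs on each blob up to a common sign. At a common point of the two sets, the space $\tilde C_D\subset\ker z$ is therefore TNN in the basis used for $\bk$. If $\tilde k_D>k_D$, it contains a TNN subspace of dimension $k_D+1$. The matrix $Z_D$ maps this subspace injectively into $Y/C^DZ$, which has dimension $k_D$. This is impossible, and the case $\tilde k_D<k_D$ is symmetric.
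\end{proof}

Wherever $\varphi_k(Y)\ne0$, the orientation of $Y$ orients $Q$. Since $\dim Q$ is even, this orients the tangent space $\Hom(Y/Y_0,Q)\cong Q^{k'}$ of the fiber, independently of a basis of $Y/Y_0$. Combining it with either orientation of $O$ gives the two \emph{standard orientations} of $R_{>0}(\bk)$.

\begin{definition}
A \emph{tangle region} is a tangle with a nonempty set $\K$ of positive distributions, whose families $(k_D)$ are pairwise distinct, and a standard orientation of each $R_{>0}(\bk)$. We identify it with the oriented open set $R=\bigsqcup_{\bk\in\K}R_{>0}(\bk)\subset\Y(\R)$.
\end{definition}

For the trivial tangle, the closure of $R$ is $\A_{n,k,4}(Z)$.

\section{Cutting a blob along a chord}\label{sec:chord}

Number a blob $D$ so that a given chord is $S=\{1,2,j,j+1\}$, with $3\le j\le d-1$. Adjoin three coordinates $\beta,\gamma,\delta$ to the torus, and put
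\[p=v_1+\beta v_2,\qquad q=\gamma v_j+\delta v_{j+1},\qquad y=p+q.\]
The \emph{cut tangle} has core $C_0+\F y$. The blob $D$ is replaced by
\[D_1=(p,v_2,\dots,v_j),\qquad D_2=(q,v_{j+1},\dots,v_d,v_{d+1}),\]
and a piece with at most four vectors is discarded. A \emph{splitting} of $\bk$ replaces $k_D$ by $k_1,k_2\ge0$, where $k_1+k_2=k_D-1$ and $k_i\le\max(|D_i|-4,0)$. Changing the signs of the $v_u$ changes the new coordinates and vectors only by signs, so the cut tangle is the same for all $\bk$.

\begin{lemma}\label{lem:cut}
The cut tangle is a tangle, and every splitting of a positive distribution is positive.
\end{lemma}

\begin{proof}
The vector $y$ is generic in a space of dimension $4$, so it lies in no old corner. This gives (B1) at all corners except those at $p$ and $q$. There it holds because $v_j,p,v_2,y$ are independent, and similarly for $q$.

For any other blob, $y$ lies in the petal containing $D$, so (B2) passes to $E/\F y$. For $D_1$, keep the petals $U_2,\dots,U_j$, and use $U_{j+1}+\dots+U_d+U_1$ at $p$. Consecutive petals share a $2$-dimensional space, so merging them does not increase $\sum(\dim U_u-2)$. The merged petal contains $D_2$ and $y$. This gives (B2) for $D_1$, and $D_2$ is symmetric.

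For positivity, choose the orthant and the signs so that $\beta,\gamma,\delta>0$ and $y=p+(-1)^{k_1}q$. Let $w_i$ be an ordered wedge of vectors of $D_i$, of degree congruent to $k_i$ modulo $2$. Then
\begin{equation}\label{eq:wedge}
y\wedge w_1\wedge w_2=p\wedge w_1\wedge w_2+w_1\wedge q\wedge w_2.
\end{equation}
Each term is zero or an ordered wedge from the sequence $p,v_2,\dots,v_j,q,v_{j+1},\dots,v_{d+1}$, of degree congruent to $k_D$. Expanding $p$ and $q$ writes it as a combination of ordered wedges from $D$. The coefficients are polynomials in $\beta,\gamma,\delta$ with nonnegative coefficients. Moving $y$ next to $c$ costs a sign that depends only on $\bk$, and we absorb it into $c\wedge y$.
\end{proof}

The chord divisor $\Theta$ of $S$ is birational to the variety $\Y$ of the cut tangle. Indeed, at a general point of $\Theta$, the vector $y$ is the unique relation among $z_1,z_2,z_j,z_{j+1}$.

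\begin{proposition}\label{prop:chord}
Let $R$ be a tangle region whose closure meets a chord divisor $\Theta$ in a Zariski dense set. Then $\Theta$ comes from a unique chord. Near a general point of $\Theta$ in the closure of $R$, the set $R$ is a half-space. The oriented boundary of $R$ along $\Theta$ is the tangle region given by the cut tangle and all splittings of the members of $\K$.
\end{proposition}

Here and below, regions are compared up to subsets of lower dimension.

\begin{proof}
Take a general point of $\Theta$ lying in $R_{\ge0}(\bk)$, with a TNN filling. Let $S\subset D$ be a chord that defines $\Theta$. By \eqref{eq:bracket}, $\Delta_J(C_D)=0$ whenever $J\cap S=\emptyset$. So $C_D$ contains a nonzero vector supported on $S$.

The divisor $\Theta$ determines the $4$-space spanned by the $v_uZ$, $u\in S$, modulo $Y_0$. At a general point, $Y/Y_0$ meets this space in a line. Since the filling is direct, no other blob has a chord defining $\Theta$. Nor does $D$ have a second one, because $k_D\ge1$ and so any five of the $v_uZ$ are independent modulo $Y_0$. This proves uniqueness. It also shows that $C_D\cap\R^S$ is spanned by the relation $y$, whose four coefficients are nonzero.

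\emph{Step 1: the signs of $y$.} The projection $C'$ of $C_D$ to the coordinates outside $S$ has dimension $k_D-1$. With compatible normalizations, for $J\cap S=\emptyset$ and $u\in S$ we have
\[\Delta_{J\cup u}(C_D)=(-1)^{\#\{i\in J:\,i<u\}}\,y_u\,\Delta_J(C').\]
Hence $y_1y_2>0$ and $y_jy_{j+1}>0$. Moreover, $y_1y_j$ has sign $(-1)^{|J\cap[3,j-1]|}$ for every basis $J$ of the matroid of $C'$. Bases are connected by single exchanges, so $k_1:=|J\cap[3,j-1]|$ is the same for all of them. Thus we may write $y=p+(-1)^{k_1}q$ with $\beta,\gamma,\delta>0$. Also, $C'$ is the direct sum of its parts supported on $[3,j-1]$ and on $[j+2,d]$.

\emph{Step 2: the two fillings.} The space $C_1=C_D\cap\R^{[1,j]}$ has dimension $k_1$, and its columns in $[3,j-1]$ have full rank. By (T3), both $C_1$ and $\R y+C_1=C_D\cap\R^{[1,j+1]}$ are TNN. We claim that $C_1$ is also TNN in the basis $D_1$. Write $\Delta$ and $\Delta'$ for its minors in the old and the new basis. They agree except for
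\[\Delta'_{2J}=\Delta_{2J}-\beta\Delta_{1J},\qquad J\subset[3,j].\]
If $j\notin J$, this is the minor of $\R y+C_1$ on $\{1,2\}\cup J$, so it is nonnegative. Suppose that $\Delta'_{2Jj}<0$ for some $J\subset[3,j-1]$. For $i\in[3,j-1]\setminus J$ we have the Pl\"ucker relation
\[\Delta'_{1Ji}\,\Delta'_{2Jj}=\Delta'_{12J}\,\Delta'_{Jij}+\Delta'_{1Jj}\,\Delta'_{2Ji},\]
where the subscripts denote sets. The right side is nonnegative, so $\Delta'_{1Ji}=0$ for all such $i$. By the full rank condition, column $1$ lies in the span of the columns $J$. But then $\Delta'_{2Jj}=\Delta_{2Jj}\ge0$, a contradiction. This proves the claim. A twisted shift gives in the same way a TNN space $C_2\subset\ker z$ on $D_2$, of dimension $k_2=k_D-1-k_1$.

Suppose that $k_1>\max(j-4,0)$. If $j=3$, then $z_1,z_2,z_3$ are dependent, so the point is not good. If $j\ge4$, then $z_1,\dots,z_4$ are dependent, so the point lies on a second chord divisor. Both are excluded, and the same applies to $k_2$. So $(k_1,k_2)$ defines a splitting $\bk'$, and our point lies in $R_{\ge0}(\bk')$.

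\emph{Step 3: the converse.} At a general point of $R_{>0}(\bk')$, the space $\R y+C_1+C_2$ is TNN in the basis $D$ by \eqref{eq:wedge}. So the point lies in $R_{\ge0}(\bk)$. It lies on no other chord divisor, and the bracket \eqref{eq:bracket} has a simple zero there. By Proposition~\ref{prop:region}, $R_{>0}(\bk)$ is locally the side on which the bracket is positive, and the other members of $\K$ stay away from the point.

\emph{Step 4: orientation.} Evaluation at $yZ$ maps $\Hom(Y/Y_0,Q)$ onto $Q$, and its kernel is the tangent space of the new fiber. Varying $\beta,\gamma,\delta$ gives the vectors $z_2$, $(-1)^{k_1}z_j$, $(-1)^{k_1}z_{j+1}$ in $Q$. A direction with value $\xi\in Q$ changes $z(y)$ at the rate $-\xi$. So it changes the bracket, which equals $\lr{z(y)\,z_2\,z_j\,z_{j+1}}$, at the rate $-\lr{\xi\,z_2\,z_j\,z_{j+1}}$. Hence an outward direction followed by the three coordinate directions gives a basis of $Q$ of constant sign. The induced orientation of $R_{>0}(\bk')$ is therefore standard.
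\end{proof}

Step 3 also shows that the hypothesis of the proposition holds whenever some member of $\K$ has a splitting along the chord.

\section{Degenerating the core}\label{sec:core}

In this section $R$ is a tangle region for which $\Y\to\Gr_{k,k+4}$ is generically finite onto its image. Then so is the map $t\mapsto Y_0(t)$. Let $\B$ be the normalization, in the field $\F$, of the closure of its image in $\Gr_{k_0,k+4}$. The bundle $\Y$ extends to a Grassmann bundle $\widehat\Y\to\B$, which is normal and projective.

Let $\Sigma\subset\B$ be a prime divisor and $\widehat\Sigma\subset\widehat\Y$ its preimage. We say that $\bk\in\K$ \emph{reaches} $\Sigma$ if the closure of $R_{>0}(\bk)$ meets $\widehat\Sigma$ in a Zariski dense set.

\subsection{Only toric divisors occur}
Choose a smooth projective toric variety $\overline T\supset T$ whose fan refines the normal fans of the Newton polytopes of all the nonzero vectors $\mu(J)$, after clearing positive denominators. Positive coefficients cannot cancel. So for each $\bk\in\K$, every nonzero $\mu(J)$ of Definition~\ref{def:dist} defines a map to projective space that is regular near the closure $\overline O\subset\overline T(\R)$.

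\begin{lemma}\label{lem:toric}
If $\bk$ reaches $\Sigma$, then $\Sigma$ is the birational transform of a divisor of $\overline T$. If that divisor meets $T$, then near a general real point of $\widehat\Sigma$, the set $R_{>0}(\bk)$ occupies both sides or neither, and its orientation extends across.
\end{lemma}

\begin{proof}
Choose a general $b\in\Sigma(\R)$ such that the closure of $R_{>0}(\bk)$ contains an open subset of the fiber over $b$. The rational maps from $\B$ to $\overline T$ and, through $C_0$, to $\Gr_{k_0,n}$ are regular at $b$. Let $t_*\in\overline O$ and $\bar C_0$ be their values.

For $t$ near $t_*$, let $I(t)$ be the intersection of the subspaces defined by the nonzero $\mu(J)$ with $|J_D|=k_D$. It contains $C_0(t)$ for general $t$, and $I(t_*)\supset\bar C_0$. Take points of $R_{>0}(\bk)$ tending to some $(b,Y)$, and a limit $\bar C$ of the corresponding spaces $C$. By \eqref{eq:filling}, the Pl\"ucker vector of $\bar C$ is a nonnegative combination of the limits of the $\mu(J)$. Hence $I(t_*)\subset\bar C$. So $Z$ is injective on $I(t_*)$ and maps it into $Y$. As $Y$ ranges over an open subset of the fiber, this forces $I(t_*)=\bar C_0$.

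Thus $I(t)$ has constant dimension $k_0$ near $t_*$, and so $C_0$ and $C_0Z$ are regular at $t_*$. Since $\overline T$ is normal, the map $\overline T\dashrightarrow\B$ is regular at $t_*$ too. Hence $\B\dashrightarrow\overline T$ is a local isomorphism at $b$. This proves the first claim.

Now suppose that the divisor meets $T$, and let $(t_m,Y_m)\in R_{>0}(\bk)$ tend to a general point of $\widehat\Sigma$. Then $t_m\to t_*\in O$. Take $t'_m\to t_*$ from the other side, and use the same fillings. Every nonzero coordinate of every $\mu(J)$ is continuous and positive at $t_*$. So the nonzero coordinates of \eqref{eq:filling} at $t_m$ and at $t'_m$ have ratios tending to $1$, and the two sequences have the same limit. This proves that both sides are occupied. The standard orientation is continuous there by its definition.
\end{proof}

\subsection{The limit tangle}
Suppose now that $\Sigma$ corresponds to a toric divisor, with open orbit $T'$. Write $T=\mathbb G_m\times T'$ so that the divisor is $x=0$. Each orthant has the form $\{\pm x>0\}\times O'$. Multiply $c$ and the blob vectors by powers of $x$ so that they have nonzero limits $\bar c$ and $\bar v_u\in\bar E=\R(T')^n/\bar C_0$. After adjusting the signs, this preserves positivity.

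The limit of a blob may be dependent. We repair it by \emph{pruning}. If the limit spans a space of dimension at most $4$, discard it. Otherwise repeat the following step as long as possible: if $\bar v_u$ and $\bar v_{u+1}$ are parallel, delete $\bar v_u$; if no such pair exists but three consecutive vectors are dependent, delete the middle one. Pruning does not depend on a distribution. The next lemma shows that it loses nothing.

\begin{lemma}\label{lem:prune}
Let $(b,Y)$ be a general point of $\widehat\Sigma$ in the closure of $R_{>0}(\bk)$, and let $D$ be a blob.
\begin{enumerate}
\item If the limit of $D$ is discarded, then $k_D=0$.
\item Otherwise pruning preserves its span, and the pruned blob has a TNN filling of dimension $k_D$ in $\ker z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take points of $R_{>0}(\bk)$ tending to $(b,Y)$. Passing to a subsequence, $C_D$ tends to a TNN space $\bar C_D\subset\R^d$ of relations among the vectors $z(\bar v_u)$. Likewise $C^D$ tends to a space $\bar C^D$ with $\bar C^DZ\subset Y$. For a suitable Pl\"ucker vector $\eta$ of $\bar C^D$,
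\begin{equation}\label{eq:limitpos}
\eta\wedge\bigwedge_{u\in J}\bar v_u\ \ge0\qquad\text{whenever }|J|\equiv k_D\pmod 2.
\end{equation}
By Lemma~\ref{lem:generic}, $Z$ is injective on the sum of $\bar C_0$ and the span of any four $\bar v_u$. Since $Y$ is general, $z$ is injective on the span of any four $\bar v_u$. So for $|J|\le4$, the wedge in \eqref{eq:limitpos} vanishes only if the $\bar v_u$, $u\in J$, are dependent.

(1) Here $z$ is injective on the whole span, so $\bar C_D$ consists of relations among the $\bar v_u$ themselves. Suppose $k_D\ge1$, and let $s\in\{1,2\}$ have the parity of $k_D$. Choose a positive matrix $Z'$ with $\dim C^D+s$ columns. Before the limit, the vectors $v_uZ'$ modulo $C^DZ'$ form a sequence in an $s$-dimensional space with positive maximal minors. Their limits are nonzero by (T2), since $\bar v_u\notin\bar C^D$.

Take a linear form $f$ that vanishes on none of these limits. Its values on them change sign at most $s-1$ times. By (T3) and (T4), $\bar C_D$ contains a nonzero vector whose signs weakly agree with those values. Applying $f$ to this relation gives a contradiction.

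(2) Consider a subsequence with the same span as the limit of $D$, and number it so that the vectors involved in the next deletion are among $\bar v_1,\bar v_2,\bar v_3$. Choose $\bar v_i$ outside their span. For $J\subset\{1,2,3\}$, let $[J]$ be the wedge in \eqref{eq:limitpos} for $J$ or for $J\cup i$, whichever has the right parity.

Comparing $[1]$, $[2]$ and $[3]$ shows that any two parallel vectors among the three are positive multiples of each other. In the second kind of deletion, $\bar v_3=a\bar v_2-a'\bar v_1$ with $a'\ne0$. Then $[23]=a'[12]$ and $[13]=a[12]$, so $a'>0$ and $a\ge0$. The case $a=0$ has just been excluded. In both kinds of deletion, therefore, the deleted vector is a nonnegative combination of its neighbors.

Substituting this combination defines a map $\R^d\to\R^{d-1}$ with nonnegative minors. Its kernel is spanned by a vector with alternating signs on two or three consecutive positions. If $\bar C_D$ contained that vector, then by (T2) and (T3) it would contain all vectors with that support. Some $z(\bar v_u)$ would then vanish, which is false. So the image of $\bar C_D$ is a TNN space of relations of the same dimension, and we continue by induction.
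\end{proof}

\begin{proposition}\label{prop:core}
Suppose that $\Sigma$ is toric and is reached by some member of $\K$. Then $\bar c$ and the pruned blobs form a tangle over $T'$. Near a general point of $\widehat\Sigma$ in the closure of $R$, the set $R$ is a half-space. The oriented boundary of $R$ along $\widehat\Sigma$ is the tangle region given by the distributions that reach $\Sigma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:prune}, a pruned blob has at least five vectors. It satisfies (B1) by construction. For (B2), take the limits $\bar U_u$ and $\bar L_u$ of the petals and of the $2$-dimensional spaces $L_u$. They satisfy
\[\bar v_u,\bar v_{u+1}\in\bar L_u\subset\bar U_u\cap\bar U_{u+1}.\]
They also retain the inequality in (B2) and the conditions on the $e_i$ and the other blobs. When $\bar v_u$ is deleted, $\bar v_{u+1}$ lies in $\bar L_{u-1}$. We then drop $\bar L_u$, and use $\bar U_u+\bar U_{u+1}$ as the petal at $\bar v_{u+1}$. This preserves all the listed properties, so (B2) holds at the end.

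Let $\bk$ reach $\Sigma$. By Lemma~\ref{lem:prune}, it vanishes on the discarded blobs. On a pruned blob $\bar D$ the map $z$ has rank $4$, so $k_D\le|\bar D|-4$. The new vectors $\mu(J)$ are limits of old ones, so their coordinates are zero or $O'$-positive. Thus $\bk$ is a positive distribution of the new tangle. The lemma also says that a general point of $\widehat\Sigma$ in the closure of the old $R_{>0}(\bk)$ lies in the new $R_{\ge0}(\bk)$.

Conversely, extend a direct TP filling of the pruned blobs by zero columns. For small $x$ of the right sign, this is a direct TNN filling of the old tangle. By Proposition~\ref{prop:region}(2), the new $R_{>0}(\bk)$ lies in the closure of the old one.

Each orthant lies on one side of $x=0$. By Proposition~\ref{prop:region}(4) for the new tangle, a general point of $\widehat\Sigma$ is approached by at most one $\bk$. So $R$ is locally a half-space there. The orientation of the fibers extends to $x=0$, so the induced orientation is standard.
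\end{proof}

\section{Canonical forms on all boundaries}\label{sec:forms}

\begin{theorem}\label{thm:main}
For every positive $Z$, the pair $(\Gr_{k,k+4},\A_{n,k,4}(Z))$ satisfies \textup{(P1)} and \textup{(P2)}. Every iterated boundary is birational, over $\Gr_{k,k+4}$, to a tangle region. In particular its underlying variety is rational.
\end{theorem}

Appendix~\ref{app:hodge} attaches a rational top form $\varpi(R)$ to every oriented semialgebraic region, compatibly with residues. We first check that it does not vanish.

\begin{lemma}\label{lem:nonzero}
For every tangle region $R$, we have $\varpi(R)\ne0$.
\end{lemma}

\begin{proof}
We use induction on $k'$. If $k'=0$, there is only one distribution. Then $R$ is an orthant and $\varpi(R)=\pm\bigwedge_i d\log t_i$. Otherwise choose $\bk\in\K$ and a blob with $k_D\ge1$. The chord $\{1,2,3,4\}$ has the splitting $(0,k_D-1)$. By Propositions~\ref{prop:chord} and~\ref{prop:hodge}, the residue of $\varpi(R)$ along its divisor is the form of a tangle region with smaller $k'$.
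\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The amplituhedron is the region of the trivial tangle. Suppose that an iterated boundary $(X,X_{\ge0})$ is birational to a tangle region $R$. The map $X\to\Gr_{k,k+4}$ is finite, so Section~\ref{sec:core} applies. Since $\widehat\Y$ is normal, its map to $\Gr_{k,k+4}$ factors through a birational morphism $\widehat\Y\to X$. This morphism is an isomorphism over the general point of each prime divisor of $X$. It is therefore enough to examine the prime divisors of $\widehat\Y$.

If a divisor dominates $\B$, its general point is good. Unless it is a chord divisor, Proposition~\ref{prop:region} shows that each of its general real points lies in $R$ or outside the closure of $R$. Chord divisors are covered by Proposition~\ref{prop:chord}. Every other prime divisor has the form $\widehat\Sigma$, and is covered by Lemma~\ref{lem:toric} and Proposition~\ref{prop:core}.

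So each prime divisor of $X$ is of one of two kinds. Along a divisor of the first kind, the region is locally absent, or present on both sides with a continuous orientation. Along a divisor of the second kind, it is locally absent or a half-space, and the boundary is again a tangle region. By induction, all iterated boundaries are tangle regions.

The orientation extends to the interior of $X_{\ge0}$ outside a set of codimension two, and hence to all of it. This proves (P1). By Proposition~\ref{prop:hodge}, the forms $\varpi(R)$ are regular along divisors of the first kind and have the required residues along those of the second kind. They are nonzero by Lemma~\ref{lem:nonzero}. This proves (P2).
\end{proof}

\begin{remark}
The Grassmannian has no nonzero holomorphic top form, so the form of the amplituhedron itself is determined by its residues. It is the expected one. By \cite{ELT}, the BCFW cells map injectively, with rational inverses, onto disjoint open sets whose union is dense in $\A_{n,k,4}(Z)$. Each cell is birationally parametrized by an orthant \cite{Pos}. Proposition~\ref{prop:hodge} then shows that our form is the signed sum of the pushforwards of the $d\log$ forms of the BCFW cells.
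\end{remark}

\section{The $4$-mass box and the failure of uniqueness}\label{sec:box}

\begin{theorem}\label{thm:counter}
Let $n=32$ and $k=16$. For all positive $Z$ outside a proper algebraic subset, some iterated boundary of $\A_{32,16,4}(Z)$ lies in a double cover of $\Gr_{8,12}$ branched along a reduced hypersurface of degree $24$. This normal variety has trivial canonical sheaf. So \textup{(P3)} fails, and the amplituhedron is not a positive geometry.
\end{theorem}

We reach this boundary by sixteen cuts, followed by sixteen degenerations.

\subsection{Sixteen chords}
Let $\Gamma$ be the graph with nine leaves $A_0,B_1,\dots,B_4,F,F',M,M'$ and seven inner vertices $A_1,\dots,A_4,G,G',N$. Its sixteen edges are
\[A_sA_{s-1},\ A_sB_s\quad(1\le s\le4),\qquad GA_4,\ GF,\qquad G'A_4,\ G'F',\qquad NG,\ NG',\ NM,\ NM'.\]
We call $A_{s-1},B_s$ the \emph{parents} of $A_s$. The parents of $G$ are $A_4,F$, and those of $G'$ are $A_4,F'$.

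The graph is connected and its only cycle is $A_4GNG'$. So we can place its vertices on a circle with no two edges crossing. If $\lambda$ is the $a$th vertex, we mark the edge $(e_\lambda^-,e_\lambda^+)=(e_{2a-1},e_{2a})$ of the trivial blob. The edges of $\Gamma$ become noncrossing chords. We cut along them one at a time, and let $k_D$ be the number of uncut chords in the piece $D$.

Each step is a splitting. Indeed, suppose that a piece has $r$ marked sides and is bounded by $h$ cut chords. Then $|D|=2r-h$. Counting edges of $\Gamma$ gives $h+k_D\le r$, with strict inequality if $r\le3$. If $k_D\ge1$, then $r\ge3$. In that case $h+k_D\le2r-4$, that is, $k_D\le|D|-4$.

After the last cut, $C=C_0$ is spanned by sixteen vectors
\[y_\epsilon=p_{\lambda,\epsilon}\pm p_{\lambda',\epsilon},\qquad \epsilon=\lambda\lambda'\text{ an edge of }\Gamma,\]
with fixed signs. Here $p_{\lambda,\epsilon}$ lies in $H_\lambda=\spn(e_\lambda^-,e_\lambda^+)$. List these vectors at $\lambda$ as $p_1,\dots,p_r$, in planar order. The region is given by the condition that $e_\lambda^-,p_1,\dots,p_r,e_\lambda^+$ have positive $2\times2$ minors for every $\lambda$.

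\subsection{Sixteen degenerations}
At a leaf, use $e_\lambda^-,e_\lambda^+$ as the basis of $H_\lambda$. At an inner vertex, use $p_1,p_r$ as the basis and write
\[e_\lambda^-=x_1p_1-x_2p_r,\qquad e_\lambda^+=x_3(x_4p_r-e_\lambda^-).\]
We require that the vectors $p_i$ in each $H_\lambda$ are pairwise independent, and that at a leaf both coordinates of $p_1$ are nonzero. Rescaling the $y_\epsilon$ acts on the coordinates of the $p_i$ by characters. These characters generate the ratios of the scalings of adjacent edges, and they include the scaling of each leaf edge. Since $\Gamma$ is connected, we can fix the scalings by setting sixteen of the coordinates equal to $1$.

We obtain a smooth irreducible model $V_0=V'\times\mathbb A^{28}$ of dimension $48$. In it the region is $V'_{>0}\times\R_{>0}^{28}$, where $V'_{>0}$ is open in $V'(\R)$. Define a chain of divisors
\[V_0\supset V_1\supset\dots\supset V_{16}\]
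as follows. At each of the seven inner vertices, set $x_4=0$ and then $x_3=0$. Finally set $x_1=0$ and $x_2=0$ at $N$. At every step the region has the next divisor as a one-sided boundary.

\begin{lemma}\label{lem:chain}
For general $Z$, the sixteen cuts and the chain $V_1,\dots,V_{16}$ give a chain of iterated boundaries. The last one maps with degree $2$ onto a sub-Grassmannian $\Gr_{8,12}\subset\Gr_{16,20}$.
\end{lemma}

\begin{proof}
We first show that $C$ extends to all of $V_0$ as the kernel of $\CC^{32}\to(\bigoplus H_\lambda)/\spn(y_\epsilon)$. Consider a linear form on $\bigoplus H_\lambda$ that kills all $y_\epsilon$. Its $18$ coordinates at the leaves determine it at $A_1,\dots,A_4,G,G'$ through the parents, and at $N$ through $M,M'$. The two remaining equations come from $NG$ and $NG'$. They are independent, since the form on $H_N$ can be varied freely through $M,M'$. So the quotient has dimension $16$ and is spanned by the leaves. Hence $C$ is a morphism $V_0\to\Gr_{16,32}$. It is TNN on the closure of the region, so $CZ$ is defined at the general point of each $V_i$.

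Following \cite{EPSTW}, we read a $4\times32$ matrix $z\perp C$ as a vector-relation configuration. It is a family of linear maps $H_\lambda\to\CC^4$ that kills all $y_\epsilon$. Call it \emph{nondegenerate} if the following open conditions hold:
\begin{itemize}
\item each $H_\lambda$ gives a line $\lambda\subset\PP^3$, and adjacent lines are distinct;
\item each $\lambda\in\{A_1,\dots,A_4,G,G'\}$ is the only line through $z(e_\lambda^-)$ that meets both its parents;
\item the lines $G,G',M,M'$ have exactly two common transversals.
\end{itemize}
A nondegenerate configuration over $V_i$ is determined by $z$ up to the choice of the transversal $N$. Indeed, $z$ gives the other lines, their intersections give the vectors $p_{\lambda,\epsilon}$, and these give the remaining coordinates $x$.

Over $V_{16}$, eight columns of $z$ vanish. Choose the other $24$ generally and construct the lines in order. The lines $G$ and $G'$ are skew, since any two skew lines can be obtained in this way. The intersection points on each line are distinct, because each successive line can be moved using its own free columns. So we get exactly two nondegenerate configurations. The configurations form a vector bundle over $V_0$, so by openness the general configuration over every $V_i$ is nondegenerate.

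Now let $W$ vary. The variety of triples $(s,z,W)$ with $s\in V_i$ and $z$ a $4$-plane in $C(s)^\perp\cap W$ is irreducible, and it is birational to $V_i\times\Gr_{20,32}$. So for general $W$, each map $V_i\dashrightarrow\Gr_4(W)$ is generically finite. For $i=16$ it has degree $2$ onto $\Gr_4(W')\cong\Gr_{8,12}$. Here $W'=W\cap\CC^{24}$ is a general $12$-plane.

The varieties $\Y$ of the intermediate cuts also map generically finitely. Their closed images contain that of $V_0$, so at a general point the lines joined by a cut chord are distinct, and $z$ determines the vectors $y_\epsilon$. Therefore none of our divisors is contracted in $\Gr_{16,20}$. Each one thus gives a prime divisor of the preceding iterated boundary, and this divisor is a wall.
\end{proof}

\subsection{The discriminant}
Represent lines by bivectors. The line through a point $a$ that meets two lines $A,B$ is the intersection $(a\wedge A)*(a\wedge B)$ of two planes, where $*$ is the shuffle product. So, as polynomials in the $4\times24$ matrix $z$, the leaves have degree $2$, the line $A_s$ has degree $2+4s$, and $G,G'$ have degree $22$. The two transversals $N$ are exchanged by changing the sign of $\sqrt\theta$, where
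\[\theta=\det\big(\lr{\lambda\,\lambda'}\big)_{\lambda,\lambda'\in\{G,G',M,M'\}}.\]
This is an $\mathrm{SL}_4$-invariant of degree $2(22+22+2+2)=96$. It therefore has degree $24$ in the Pl\"ucker coordinates of $z$.

\begin{lemma}\label{lem:squarefree}
The polynomial $\theta$ is squarefree.
\end{lemma}

\begin{proof}
First fix skew lines $G,G'$, and use them as the two coordinate planes of $\CC^4$. Split the $4\times2$ matrices defining $M$ and $M'$ into square blocks $M_1,M_2$ and $M_1',M_2'$. Up to a nonzero constant, $\theta$ is the discriminant $\operatorname{tr}^2-4\det$ of
\[\operatorname{adj}(M_1')\,M_1\operatorname{adj}(M_2)\,M_2'.\]
The discriminant of a $2\times2$ matrix is irreducible. The product map is smooth wherever three of the four blocks are invertible, which is the complement of a set of codimension $2$. So $\theta$ has no repeated factor involving the columns of $M,M'$.

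Suppose that $\theta$ has an irreducible factor not involving those columns. Along its zero divisor, $\theta$ vanishes for all $M,M'$. If $G,G'$ are distinct lines that meet, then
\[\theta=\big(\lr{GM}\lr{G'M'}-\lr{GM'}\lr{G'M}\big)^2\]
is not identically zero. So $G$ and $G'$ must be linearly dependent bivectors along this divisor.

For a fixed line $A$, the bivector $(a\wedge A)*(a\wedge B)$ vanishes only if $a\in A$, or $a\wedge B=0$, or the two planes coincide. Each condition has codimension $2$. By induction, the loci $A_s=0$, $G=0$ and $G'=0$ have codimension at least $2$. If $G$ and $G'$ are nonzero and proportional, then $z(e^-_{G'})\in G$, which again has codimension $2$. So no such divisor exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Positive matrices are Zariski dense, so we may take $W$ general. By Lemma~\ref{lem:chain}, the normalization $X$ of $\Gr_4(W')$ in the field obtained by adjoining $\sqrt\theta$ underlies an iterated boundary. By Lemma~\ref{lem:squarefree} and Kleiman's transversality theorem \cite{Kle}, $\theta$ cuts out a reduced divisor of degree $24$ on $\Gr_4(W')$.

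The double cover branched along a reduced divisor of a smooth variety is normal, so this cover is $X$. The canonical sheaf of $\Gr_{4,12}$ is $\mathcal O(-12)$. Hence that of $X$ is the pullback of $\mathcal O(-12+24/2)=\mathcal O$. Explicitly, the standard volume element of the Grassmannian divided by $\sqrt\theta$ is a nonzero top form that is regular on the smooth locus of $X$. Adding it to the form of Theorem~\ref{thm:main} changes no residue. So (P3) fails.
\end{proof}

\begin{remark}
The counterexample cannot be avoided by requiring boundary components to be normal instead of normalizing them. Since $X$ maps with degree $2$ onto its image, some wall in our chain is not normal, so that requirement fails too.
\end{remark}

\appendix
\section{Background on logarithmic forms}\label{app:hodge}

The following is a version of the construction of Brown and Dupont \cite{BD}. We use Deligne's splitting, so no hypothesis on the genus is needed.

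\begin{proposition}\label{prop:hodge}
To each oriented open semialgebraic set $R$ in the smooth real locus of an irreducible $d$-dimensional variety, one can attach a rational $d$-form $\varpi(R)$ with the following properties.
\begin{enumerate}
\item It is additive, it is invariant under real birational maps, and it ignores subsets of lower dimension.
\item On a normal model it has at most a simple pole along each prime divisor. The residue is $\varpi$ of the oriented boundary of $R$ along that divisor, counted with multiplicity.
\item For an orthant in a split torus it is $\pm\bigwedge_i d\log t_i$. For an oriented point it is $\pm1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a smooth Zariski open set $U$ such that $R\cap U$ is a union of oriented components of $U(\R)$. It defines a class in $H_d^{BM}(U(\CC))\cong H^d(U(\CC))$. Deligne's splitting $H^d(U,\CC)=\bigoplus I^{p,q}$ is preserved by morphisms of mixed Hodge structures. Its summand $I^{d,d}$ lies in $F^d$, which is the space of logarithmic $d$-forms on $U$ \cite{Del,PS}. Define $\varpi(R)$ to be $(2\pi i)^d$ times the $I^{d,d}$ component of the class, with a universal sign depending on $d$. Restriction to a smaller open set is a morphism of mixed Hodge structures, which gives (1).

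For (2), shrink $U$ so that it is the complement of a smooth divisor $\Sigma$ in a smooth variety. The residue $H^d(U)\to H^{d-1}(\Sigma)(-1)$ is a morphism of mixed Hodge structures. It is dual to the boundary map in Borel--Moore homology, and on logarithmic forms it is the Poincar\'e residue \cite{PS}. We choose the universal signs to match the two. Property (3) holds because the top cohomology of a torus equals $I^{d,d}$, and an orthant meets the compact torus once, transversally.
\end{proof}

\end{document}
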